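\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Ergodic averages in high dimensions]{The sharp dependence on the dimension\\ in the multiparameter dominated ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the constant in the dominated ergodic theorem for cubes grows with the number of parameters. For $d$ commuting positive contractions of $L^p$, $1<p<\infty$, it is at most $C_pd^{1/(2p)}$, and this order is attained by measure preserving transformations. The same bound holds for $r$-variations when $r>2$ and $r\ge p$. Without commutativity the classical constant $(p/(p-1))^d$ cannot be improved.
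\end{abstract}
\maketitle

\section{Introduction}
Ergodic averages over cubes go back to Wiener \cite{W}. His theorem was extended from transformations to operators by Dunford and Schwartz \cite{DS} and by Brunel \cite{Br}, see also \cite[Chapter 6]{K}. The classical proofs give constants which grow at least exponentially with the number of parameters. In this paper we find the true order of growth.

Let $(X,\mathfrak m)$ be a $\sigma$-finite measure space, let $1<p<\infty$ and $p'=p/(p-1)$. For positive linear contractions $T_1,\dots,T_d$ of $L^p=L^p(X)$ and $N\in\N$ put
\begin{equation}\label{eq:A}
A_N:=M_N(T_1)\cdots M_N(T_d),\qquad M_N(z):=\frac1N\sum_{n=0}^{N-1}z^n.
\end{equation}
Thus $A_N$ is the average of $T_1^{n_1}\cdots T_d^{n_d}$ over $\{0,\dots,N-1\}^d$. The $r$-variation of a sequence $(a_N)$ is
\[
V^r(a_N):=\sup_{N_0<\dots<N_J}\Big(\sum_{j=1}^J|a_{N_j}-a_{N_{j-1}}|^r\Big)^{1/r}.
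\]
Applying Akcoglu's theorem \cite{A} to one factor at a time gives
\begin{equation}\label{eq:iter}
\big\|\sup_N|A_Nf|\big\|_p\le (p')^d\|f\|_p.
\end{equation}

Our results are the following.
\begin{enumerate}
\item For commuting operators the optimal constant in \eqref{eq:iter} has order $d^{1/(2p)}$, see Theorem~\ref{thm:max}.
\item The same is true for $r$-variations with $r>2$ and $r\ge p$, see Theorem~\ref{thm:var}.
\item For operators which need not commute \eqref{eq:iter} is sharp, see Theorem~\ref{thm:nc}.
\end{enumerate}

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $p$ and on parameters shown as subscripts. In particular $C$ never depends on $d$, on $X$ or on the operators. Operator norms are taken on $L^p$. It suffices to prove the upper bounds for real functions.

\subsection{Commuting operators}
\begin{theorem}\label{thm:max}
Let $1<p<\infty$ and let $T_1,\dots,T_d$ be commuting positive contractions of $L^p$. Then for every $f\in L^p$ we have
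\begin{equation}\label{eq:max}
\big\|\sup_{N\in\N}|A_Nf|\big\|_p\lesssim d^{\frac1{2p}}\|f\|_p.
\end{equation}
For every $d$ there are commuting measure preserving transformations of a finite probability space for which the best constant in \eqref{eq:max} is at least $\frac18d^{1/(2p)}$.
\end{theorem}

\begin{theorem}\label{thm:var}
Under the same assumptions, if $r>2$ and $r\ge p$, then
\begin{equation}\label{eq:var}
\|V^r(A_Nf:N\in\N)\|_p\lesssim_r d^{\frac1{2p}}\|f\|_p.
\end{equation}
The order in $d$ is optimal, and \eqref{eq:var} is false for $r<p$.
\end{theorem}

Nothing is assumed about the action of the operators on other Lebesgue spaces. By Calder\'on's transference principle the lower bound in Theorem~\ref{thm:max} also holds for the coordinate shifts of $\Z^d$. Hence the maximal function over the cubes $\{0,\dots,N-1\}^d$ has norm comparable to $d^{1/(2p)}$ on $\ell^p(\Z^d)$.

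The closest earlier results concern the symmetric cubes $[-N,N]^d$, for which the bounds do not depend on the dimension. In $\R^d$ this was proved by Bourgain \cite{B1} and Carbery \cite{C} for $p>3/2$, and by Bourgain \cite{B2} for all $p>1$. In $\Z^d$ the range $p>3/2$, with variational estimates and ergodic consequences, is due to Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW}. The maximal inequality for all $p>1$ was recently obtained by Mirek, Szarek and Wr\'obel \cite{MSW}. These theorems transfer to two-sided averages of commuting invertible transformations.

Much less was known about the one-sided averages \eqref{eq:A}. For transformations the covering arguments of Stein and Str\"omberg \cite{SS} and Lindenstrauss \cite{L} yield the order $(d\log d)^{1/p}$. For general commuting positive contractions we know of no earlier subexponential bound. In this setting we have neither a covering lemma nor a joint dilation which would reduce matters to Fourier analysis on $\Z^d$. We shall replace multiplier estimates by the uniform convexity of $L^p$ and $L^{p'}$.

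The exponent has a simple explanation. Along the main diagonal the cube of side $N$ has its center at distance about $\sqrt d\,N$ from the origin, while most of its mass lies within $O(N)$ of the center in that direction. So each dyadic range of $N$ contains about $\sqrt d$ essentially different averages. Proposition~\ref{prop:drift} shows that everything other than this drift is smaller by a power of $d$. This gain lets us sum over all scales without a logarithmic loss.

We do not determine the order of the weak type $(1,1)$ constant, nor that of the $r$-variation for $2<r<p$.

\subsection{Operators which do not commute}
Inequality \eqref{eq:iter} does not use commutativity, but every improvement of it must do so.

\begin{theorem}\label{thm:nc}
For every $d\in\N$ and $1<p<\infty$ the constant $(p')^d$ in \eqref{eq:iter} is the best possible for arbitrary positive contractions. This remains true for self-adjoint Markov operators on finite probability spaces.
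\end{theorem}

Section~\ref{sec:abs} contains a general criterion for maximal and variational bounds. In Section~\ref{sec:app} we verify it for the averages \eqref{eq:A}. The examples are given in the appendices.

\section{A criterion for families of positive contractions}\label{sec:abs}
\subsection{Preliminaries}
We use three known facts about a single positive contraction $P$ of $L^p$. The first is Akcoglu's theorem \cite{A}:
\begin{equation}\label{eq:akc}
\big\|\sup_N|M_N(P)f|\big\|_p\le p'\|f\|_p.
\end{equation}
The second is its variational form \cite[Section 3]{LX}:
\begin{equation}\label{eq:lx}
\|V^r(M_N(P)f:N\in\N)\|_p\lesssim_r\|f\|_p,\qquad r>2.
\end{equation}
The third is the transference inequality \cite{AS,CRW}: for a summable sequence $a=(a_n)_{n\ge0}$,
\begin{equation}\label{eq:tr}
\Big\|\sum_{n\ge0}a_nP^n\Big\|\le\|g\mapsto a*g\|_{\ell^p(\Z)\to\ell^p(\Z)}.
\end{equation}

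An operator $G=c(I-P)$, with $c>0$ and $P$ a positive contraction, will be called a \emph{generator}. Sums of generators are generators, and $e^{-uG}$ is a positive contraction for $u\ge0$. Given a generator $H$ and $\tau>0$ we set
\begin{equation}\label{eq:RSQ}
R_\tau:=(I+\tau H)^{-1},\qquad S_\tau:=R_\tau(I-R_\tau),\qquad Q_\tau:=3R_\tau^2-2R_\tau^3.
\end{equation}
Then $R_\tau$ is a positive contraction and $\tau\partial_\tau R_\tau=-S_\tau$. Consequently
\begin{equation}\label{eq:dQ}
\tau\partial_\tau Q_\tau=-6S_\tau^2,\qquad \lim_{\tau\to0}\|Q_\tau-I\|=0.
\end{equation}
If $H=c(I-P)$, then $R_\tau=(1-\lambda)\sum_n\lambda^nP^n$ with $\lambda=c\tau/(1+c\tau)$. This is a convex combination of the averages $M_N(P)$. By \eqref{eq:akc} the monotone operator $R_*f:=\sup_NM_N(P)|f|$ therefore satisfies
\begin{equation}\label{eq:R*}
|R_\tau f|\le R_*f,\qquad\|R_*f\|_p\le p'\|f\|_p.
\end{equation}

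\subsection{Auxiliary estimates}
\begin{lemma}\label{lem:LP}
Let $H$ be a generator and $\tau_k=\tau_02^{k/2}$. Uniformly in $H$ and $\tau_0>0$ we have
\begin{align}
\Big\|\Big(\sum_{k\ge1}|S_{\tau_k}f|^2\Big)^{1/2}\Big\|_p&\lesssim\|f\|_p,\label{eq:LP}\\
\|V^r(Q_{\tau_k}f:k\ge1)\|_p&\lesssim_r\|f\|_p,\qquad r>2.\label{eq:VQ}
\end{align}
\end{lemma}
\begin{proof}
We may restrict $k$ to a finite set. Write $H=c(I-P)$ and $\psi(w)=w(1+w)^{-2}$. For $\operatorname{Re}w\ge0$ we have $|\psi(w)|+|w\psi'(w)|\lesssim\min\{|w|,|w|^{-1}\}$. Hence, for any choice of signs, the function
\[
m(\theta)=\sum_k\pm\psi\big(c\tau_k(1-e^{i\theta})\big)
\]
satisfies $|m(\theta)|+|\theta m'(\theta)|\lesssim1$ for $|\theta|\le\pi$. By the Marcinkiewicz theorem it is a multiplier on $\ell^p(\Z)$ with norm $\lesssim1$. Now \eqref{eq:tr} gives $\|\sum_k\pm S_{\tau_k}\|\lesssim1$, and Khintchine's inequality gives \eqref{eq:LP}.

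Let $C_u=u^{-1}\int_0^ue^{-yH}\,dy$. This is the norm limit of $M_{\lceil u/h\rceil}(e^{-hH})$ as $h\to0$, so \eqref{eq:lx} holds for $C_u$ with $u$ in any finite set. With $w(v)=(3v-v^2)e^{-v}$, integration by parts gives
\[
Q_\tau=\int_0^\infty w(v)e^{-v\tau H}\,dv=-\int_0^\infty vw'(v)\,C_{v\tau}\,dv.
\]
Minkowski's inequality now yields \eqref{eq:VQ}.
\end{proof}

For $k\ge1$ let $J_k:=[2^k,2^{k+1}]$. For a function $\phi$ on $J_k\cap\N$ and $1\le q<\infty$ define the norm
\[
\|\phi\|_{v^q_k}:=\max\Big(|\phi(N_0)|^q+\sum_{j\ge1}|\phi(N_j)-\phi(N_{j-1})|^q\Big)^{1/q},
\]
where the maximum is over all increasing sequences $(N_j)$ in $J_k\cap\N$. It dominates both the maximum of $|\phi|$ and the $q$-variation of $\phi$. The next lemma is a standard inequality of Sobolev type, compare \cite{JSW}.

\begin{lemma}\label{lem:sob}
If $\phi:J_k\to\R$ is Lipschitz, then
\[
\|\phi\|_{v^p_k}^p\lesssim\int_{J_k}|\phi(t)|^{p-1}\big(|\phi(t)|+t|\phi'(t)|\big)\frac{dt}t.
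\]
\end{lemma}
\begin{proof}
Put $\Phi=|\phi|^{p-1}\phi$. Then $|\phi(t)-\phi(u)|^p\le2^{p-1}|\Phi(t)-\Phi(u)|$. So the left-hand side is at most $\sup|\Phi|+2^{p-1}\int|\Phi'|$. It remains to note that $\sup|\Phi|\le2^{-k}\int|\Phi|+\int|\Phi'|$ and $|\Phi'|=p|\phi|^{p-1}|\phi'|$.
\end{proof}

\subsection{Summation over the scales}
For $p<2$ the next proof uses the bootstrap of Nagel, Stein and Wainger \cite{NSW} and of Duoandikoetxea and Rubio de Francia \cite{DR}. Carbery \cite{C} applied it in high dimensions, and Mirek, Stein and Zorin-Kranich \cite[Section 2]{MSZ} gave an abstract version which covers short variations. In the form below it stays within one space $L^p$ and preserves the sharp power of the constant.

\begin{theorem}\label{thm:abs}
Let $(A_t)_{t\ge1}$ be positive contractions of $L^p$, with $A_1=I$, such that $t\mapsto A_t$ is a polynomial on each interval $[N,N+1]$. Let $H$ be a generator such that
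\begin{equation}\label{eq:H0}
\lim_{\tau\to\infty}\|(A_t-I)R_\tau\|=0,\qquad t\ge2.
\end{equation}
Let $\tau_k=\tau_02^{k/2}$ for some $\tau_0>0$, and put
\[
U^{k,s}_t:=(A_t-\one_{s>1}I)S_{s\tau_k},\qquad k\ge1,\quad s>0,\quad t\in J_k.
\]
Suppose that for some $\Lambda\ge1$ and $\delta>0$, and all such $k,s$ and non-integer $t$,
\begin{equation}\label{eq:H1}
\|U_t^{k,s}\|^{p-1}\big(\|U_t^{k,s}\|+t\|\partial_tU_t^{k,s}\|\big)\le\Lambda\min\{s,s^{-1}\}^\delta.
\end{equation}
Then
\begin{align}
\big\|\sup_{N\in\N}|A_Nf|\big\|_p&\lesssim_\delta\Lambda^{1/p}\|f\|_p,\label{eq:C1}\\
\|V^r(A_Nf:N\in\N)\|_p&\lesssim_{\delta,r}\Lambda^{1/p}\|f\|_p,\qquad r>2,\ r\ge p.\label{eq:C2}
\end{align}
\end{theorem}
\begin{proof}
Fix $K\in\N$ and restrict attention to $1\le k\le K$ and $N\le2^{K+1}$. Our bounds will not depend on $K$, so this is enough. Let $A_*f=\max_NA_N|f|$ and let $B$ be the norm of $A_*$ on $L^p$. Then $1\le B<\infty$. Put $\sigma=\max\{2,p\}$ and $\omega(s)=\min\{s,s^{-1}\}^\delta$.

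We first show that for all $g_k\in L^p$ and $s>0$,
\begin{equation}\label{eq:vec}
\Big\|\Big(\sum_k\|U_N^{k,s}g_k\|_{v^\sigma_k}^\sigma\Big)^{1/\sigma}\Big\|_p
\lesssim B^{1-p/\sigma}(\Lambda\omega(s))^{1/\sigma}\Big\|\Big(\sum_k|g_k|^\sigma\Big)^{1/\sigma}\Big\|_p,
\end{equation}
where the inner norm is taken in the variable $N$. Lemma~\ref{lem:sob}, H\"older's inequality on $X$ and \eqref{eq:H1} give
\begin{equation}\label{eq:one}
\int_X\|U_N^{k,s}g\|_{v^p_k}^p\,d\mathfrak m\lesssim\Lambda\omega(s)\|g\|_p^p.
\end{equation}
For $p\ge2$ we obtain \eqref{eq:vec} by summing over $k$.

Let $p<2$. For each $k$ fix an increasing sequence $(N_{k,j}(x))_j$ in $J_k\cap\N$ which depends measurably on $x$. Consider the linear map which sends $(g_k)$ to the array, indexed by $(k,j)$, of initial values and increments of $N\mapsto U_N^{k,s}g_k(x)$ along these sequences. By \eqref{eq:one} its norm from $L^p(\ell^p)$ to $L^p(\ell^p)$ is $\lesssim(\Lambda\omega(s))^{1/p}$. If $g=\max_k|g_k|$, then positivity and \eqref{eq:R*} give
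\[
|U_N^{k,s}g_k|\le2A_*(R_*g+R_*R_*g).
\]
So its norm from $L^p(\ell^\infty)$ to $L^p(\ell^\infty)$ is $\lesssim B$. We complexify and interpolate, with weight $p/2$ on the first bound. Choosing the sequences so that they attain the norms $v^2_k$, we get \eqref{eq:vec}.

Next write $A_N-Q_{\tau_k}=A_N(I-Q_{\tau_k})+(A_N-I)Q_{\tau_k}$. By \eqref{eq:dQ} and \eqref{eq:H0}, for $N\in J_k$ we have
\begin{equation}\label{eq:rep}
A_N-Q_{\tau_k}=6\int_0^\infty U_N^{k,s}S_{s\tau_k}\frac{ds}s.
\end{equation}
The integral converges absolutely by \eqref{eq:H1} and continuity in $t$. Define
\[
\mathcal Ef:=\Big(\sum_k\|A_Nf-Q_{\tau_k}f\|_{v^\sigma_k}^\sigma\Big)^{1/\sigma}.
\]
We insert \eqref{eq:rep} and apply Minkowski's inequality, then \eqref{eq:vec} with $g_k=S_{s\tau_k}f$, and finally \eqref{eq:LP} with $s\tau_0$ in place of $\tau_0$. Since $\sigma\ge2$, this yields
\begin{equation}\label{eq:E}
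\|\mathcal Ef\|_p\lesssim_\delta B^{1-p/\sigma}\Lambda^{1/\sigma}\|f\|_p.
\end{equation}
For $f\ge0$ we have $A_*f\le f+3R_*^2f+2R_*^3f+\mathcal Ef$. Thus $B\lesssim_\delta B^{1-p/\sigma}\Lambda^{1/\sigma}$. As $B$ is finite, it follows that $B\lesssim_\delta\Lambda^{1/p}$, which is \eqref{eq:C1}.

Now \eqref{eq:E} gives $\|\mathcal Ef\|_p\lesssim_\delta\Lambda^{1/p}\|f\|_p$. Put $e_N=A_Nf-Q_{\tau_k}f$ for $2^k\le N<2^{k+1}$. Along an increasing sequence, each dyadic block is entered at most once and left at most once. Hence $V^\sigma(e_N)\le3\mathcal Ef$. For $r\ge\sigma$ we conclude that
\[
V^r(A_Nf:N<2^{K+1})\le2A_*f+V^r(Q_{\tau_k}f:k\ge1)+3\mathcal Ef,
\]
where the first term accounts for $N=1$. Together with \eqref{eq:VQ} this proves \eqref{eq:C2}.
\end{proof}

\section{Application to ergodic averages}\label{sec:app}
In this section $T_1,\dots,T_d$ are commuting positive contractions of $L^p$. As in \cite{MSW}, we pass to a real parameter by interpolating linearly in each factor. For $t=N+\theta$, with $N\in\N$ and $0\le\theta\le1$, let
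\[
M_t:=(1-\theta)M_N+\theta M_{N+1},\qquad A_t:=\prod_{i=1}^dM_t(T_i),\qquad L:=\sum_{i=1}^d(I-T_i).
\]

\subsection{Estimates at a single scale}
For $1<q<\infty$ the modulus of convexity of $L^q$ is of power type $\sigma(q):=\max\{2,q\}$, see \cite{H}. That is, if $\|y\|_q\le\|x\|_q\le1$, then
\begin{equation}\label{eq:uc}
\|x-y\|_q\lesssim_q\Big(\|x\|_q-\Big\|\frac{x+y}2\Big\|_q\Big)^{1/\sigma(q)}.
\end{equation}
The use of uniform convexity for ergodic averages goes back to G.~Birkhoff \cite{Bi}. For a polynomial $\pi$ we denote by $|\pi|_1$ the sum of the absolute values of its coefficients.

\begin{lemma}\label{lem:defect}
Let $T$ be a contraction of $L^q$, let $N\ge2$ and $N\le t\le N+1$. If $\pi$ has degree at most $N+1$ and $\pi(1)=0$, then for $\|x\|_q\le1$ we have
\[
\|\pi(T)x\|_q\lesssim_q|\pi|_1\big(\|x\|_q-\|M_t(T)x\|_q\big)^{1/\sigma(q)}.
\]
\end{lemma}
\begin{proof}
Let $1\le m\le N/2$ and $n\in\{N,N+1\}$. The first $2m\lfloor n/(2m)\rfloor\ge n/2$ elements of $\{0,\dots,n-1\}$ split into pairs $\{j,j+m\}$. Since $T$ is a contraction, it follows that
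\[
\|M_n(T)x\|_q\le\frac12\|x\|_q+\frac12\Big\|\frac{x+T^mx}2\Big\|_q.
\]
By convexity the same bound holds for $M_t(T)x$. Therefore
\[
\|x\|_q-\Big\|\frac{x+T^mx}2\Big\|_q\le2\big(\|x\|_q-\|M_t(T)x\|_q\big),
\]
and \eqref{eq:uc} proves the lemma for $\pi=1-z^m$. The function $m\mapsto\|x-T^mx\|_q$ is subadditive and $N+1\le4\lfloor N/2\rfloor$. So the lemma holds for $1-z^m$ whenever $m\le N+1$. Finally, if $\pi=\sum_ma_mz^m$ and $\pi(1)=0$, then $\pi=-\sum_ma_m(1-z^m)$.
\end{proof}

\begin{proposition}\label{prop:drift}
Let $\gamma:=\min\{1/p,1/p'\}$. For non-integer $t>2$ we have
\begin{align}
\|\partial_tA_t\|+\|LA_t\|&\lesssim d^{1/2}t^{-1},\label{eq:first}\\
\|\partial_tA_t+\tfrac12LA_t\|&\lesssim d^{1/2-\gamma}t^{-1}.\label{eq:second}
\end{align}
\end{proposition}
\begin{proof}
Let $N<t<N+1$. For a polynomial $\pi$ put
\[
D(\pi):=\sum_{i=1}^d\pi(T_i)\prod_{j\ne i}M_t(T_j).
\]
We claim that if $\pi_1,\pi_2$ have degree at most $N+1$ and vanish at $1$, then
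\begin{equation}\label{eq:D}
\|D(\pi_1)\|\lesssim d^{1/2}|\pi_1|_1,\qquad
\|D(\pi_1\pi_2)\|\lesssim d^{1/2-\gamma}|\pi_1|_1|\pi_2|_1.
\end{equation}
Take unit vectors $f\in L^p$ and $g\in L^{p'}$, and set
\[
f_i=\prod_{j<i}M_t(T_j)f,\qquad g_i=\prod_{j>i}M_t(T_j^*)g.
\]
Then $\langle D(\pi)f,g\rangle=\sum_i\langle\pi(T_i)f_i,g_i\rangle$. Let
\[
\alpha_i=(\|f_i\|_p-\|f_{i+1}\|_p)^{1/\sigma(p)},\qquad
\beta_i=(\|g_i\|_{p'}-\|g_{i-1}\|_{p'})^{1/\sigma(p')}.
\]
Lemma~\ref{lem:defect}, applied to $T_i$ and to $T_i^*$, gives
\[
\|\pi_l(T_i)f_i\|_p\lesssim|\pi_l|_1\alpha_i,\qquad
\|\pi_l(T_i^*)g_i\|_{p'}\lesssim|\pi_l|_1\beta_i,\qquad l=1,2.
\]
By telescoping, $\sum_i\alpha_i^{\sigma(p)}\le1$ and $\sum_i\beta_i^{\sigma(p')}\le1$. One of the numbers $1/\sigma(p)$ and $1/\sigma(p')$ equals $1/2$, and the other equals $\gamma$. H\"older's inequality thus gives
\[
\sum_i\min\{\alpha_i,\beta_i\}\le d^{1/2},\qquad\sum_i\alpha_i\beta_i\le d^{1/2-\gamma}.
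\]
The first bound proves the first part of \eqref{eq:D}. The second proves the second part, after $\pi_2(T_i)$ is moved onto $g_i$.

Now $\partial_tA_t=D(M_{N+1}-M_N)$ and $LA_t=D((1-z)M_t)$. Both polynomials have degree at most $N+1$, vanish at $1$ and satisfy $|\cdot|_1\le2/N$. This proves \eqref{eq:first}.

The operator in \eqref{eq:second} is $D(\rho)$, where
\[
\rho=M_{N+1}-M_N+\tfrac12(1-z)M_t,\qquad|\rho|_1\le3/N.
\]
Since $M_N'(1)=(N-1)/2$, we have $\rho(1)=\rho'(1)=0$. Hence $\rho=(1-z)\tilde\rho$ with $\tilde\rho(1)=0$. The coefficients of $\tilde\rho$ are partial sums of those of $\rho$, so $|\tilde\rho|_1\le(N+1)|\rho|_1\lesssim1$. Finally,
\[
\rho=\rho\cdot(1-M_N)+\tilde\rho\cdot\frac{1-z^N}N,
\]
and the second part of \eqref{eq:D} applies to both products.
\end{proof}

\subsection{The choice of the generator}
If $G=c(I-P)$ is a generator, then so is $G^{1/2}=c^{1/2}(I-P)^{1/2}$, because the Taylor coefficients of $1-(1-z)^{1/2}$ are nonnegative and sum to one. Such square roots already occur in \cite{DS,Br}. We recall the subordination formulas
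\[
G^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(I-e^{-uG})\frac{du}{u^{3/2}},\qquad
e^{-vG^{1/2}}=\int_0^\infty\eta_v(u)e^{-uG}\,du,
\]
where $\eta_v(u)=(2\sqrt\pi)^{-1}vu^{-3/2}e^{-v^2/(4u)}$. They are identities between absolutely convergent power series in $P$.

\begin{lemma}\label{lem:sub}
Let $G$ be a generator and let $W$ be a bounded operator. Then
\begin{equation}\label{eq:sub1}
\|WG^{1/2}\|\lesssim\|W\|^{1/2}\|WG\|^{1/2}.
\end{equation}
If $H=\varepsilon G^{1/2}+G'$, where $\varepsilon>0$ and $G'$ is a generator commuting with $G$, then
\begin{equation}\label{eq:sub2}
\|WG(I+\tau H)^{-1}\|\lesssim(\varepsilon\tau)^{-1}\|W\|^{1/2}\|WG\|^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{eq:sub1} insert $\|W(I-e^{-uG})\|\le\min\{2\|W\|,u\|WG\|\}$ into the first subordination formula. Integration by parts in the second gives $\|Ge^{-vG^{1/2}}\|\le\|\eta_v'\|_{L^1}\lesssim v^{-2}$. Since
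\[
(I+\tau H)^{-1}=\int_0^\infty e^{-v}e^{-v\varepsilon\tau G^{1/2}}e^{-v\tau G'}\,dv,
\]
the left-hand side of \eqref{eq:sub2} is $\lesssim\int_0^\infty\min\{\|WG\|,(v\varepsilon\tau)^{-2}\|W\|\}\,dv$. This integral has the required size.
\end{proof}

We will use \eqref{eq:RSQ} with
\begin{equation}\label{eq:H}
H:=L^{1/2}+\frac1d\sum_{i=1}^d(I-T_i)^{1/2},\qquad\tau_k:=d^{-1/4}2^{k/2}.
\end{equation}
The first term of $H$ is adapted to the drift. The second is needed for the decay at very large scales in \eqref{eq:e3}.

\begin{lemma}\label{lem:three}
For $k\ge1$, $t\in J_k$ and $s>0$ we have
\begin{align}
\|A_t(I-R_{s\tau_k})\|&\lesssim s,\label{eq:e1}\\
t\|(\partial_tA_t)R_{s\tau_k}\|&\lesssim d^{1/2}(s^{-1}+d^{-\gamma})\qquad(t\notin\N),\label{eq:e2}\\
\|(A_t-I)R_{s\tau_k}\|&\lesssim d^3s^{-1}.\label{eq:e3}
\end{align}
\end{lemma}
\begin{proof}
All the operators involved commute. By \eqref{eq:first} and continuity, $\|A_tL\|\lesssim\tau_k^{-2}$. Also $\|A_t(I-T_i)\|\lesssim t^{-1}\le\tau_k^{-2}$. Thus \eqref{eq:sub1} gives $\|A_tH\|\lesssim\tau_k^{-1}$. Since $I-R_\tau=\tau HR_\tau$, we obtain \eqref{eq:e1}.

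By \eqref{eq:sub2} with $G=L$, $W=A_t$ and $\varepsilon=1$,
\[
\|A_tLR_{s\tau_k}\|\lesssim s^{-1}\tau_k^{-2}\lesssim d^{1/2}(st)^{-1}.
\]
Together with \eqref{eq:second} this proves \eqref{eq:e2}.

Lastly, $1-M_t=(1-z)w$, where the polynomial $w$ has nonnegative coefficients with sum $(t-1)/2$. By \eqref{eq:sub2} with $G=I-T_i$, $W=w(T_i)$ and $\varepsilon=1/d$,
\[
\|(I-M_t(T_i))R_{s\tau_k}\|\lesssim d\,t^{1/2}(s\tau_k)^{-1}\lesssim d^{5/4}s^{-1}.
\]
Now \eqref{eq:e3} follows from $I-A_t=\sum_i\big(\prod_{j<i}M_t(T_j)\big)(I-M_t(T_i))$.
\end{proof}

\subsection{Maximal and variational inequalities}
\begin{proof}[Proof of \eqref{eq:max} and \eqref{eq:var}]
We apply Theorem~\ref{thm:abs} with the choice \eqref{eq:H}. Condition \eqref{eq:H0} follows from \eqref{eq:e3}. Denote the left-hand side of \eqref{eq:H1} by $\Theta$.

If $s\le1$, then \eqref{eq:e1} and \eqref{eq:first} give $\Theta\lesssim d^{1/2}s^{p-1}$.

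If $s>1$, then \eqref{eq:e3} gives $\|U_t^{k,s}\|\lesssim\min\{1,d^3/s\}$. Using \eqref{eq:e2} and $1\le d^{1/2-\gamma}$, we get
\[
\Theta\lesssim d^{1/2}\min\{1,d^3/s\}^{p-1}(s^{-1}+d^{-\gamma}).
\]
For $s\le d^6$ we have $d^{-\gamma}\le s^{-\gamma/6}$. For $s>d^6$ we have $d^3/s\le s^{-1/2}$.

Therefore \eqref{eq:H1} holds with $\Lambda\lesssim d^{1/2}$ and $\delta=\min\{\gamma/6,(p-1)/2\}$. The conclusions \eqref{eq:C1} and \eqref{eq:C2} are then \eqref{eq:max} and \eqref{eq:var}.
\end{proof}

\appendix
\section{Lower bounds for transformations}
\begin{proof}[Sharpness in Theorems~\ref{thm:max} and~\ref{thm:var}]
Let $X=\Z/5d^2\Z$ with the uniform measure, and let $T_if(x)=f(x-1)$ for all $i$. Then $A_Nf(x)=\mathbb Ef(x-\xi_N)$, where $\xi_N$ is a sum of $d$ independent variables uniform on $\{0,\dots,N-1\}$. Its mean is $d(N-1)/2$, and for $N\le2d$ its variance is at most $d^3/3$.

Let $f$ be the indicator of the image in $X$ of $\{y\in\Z:|y|\le2d^{3/2}\}$. This set has at most $5d^{3/2}$ points. For each integer $0\le x<d^2$ there is $N\le2d$ with $|x-\mathbb E\xi_N|\le d/2$. By Chebyshev's inequality,
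\[
A_Nf(x)\ge\mathbb P\big(|\xi_N-\mathbb E\xi_N|\le d^{3/2}\big)\ge\tfrac23.
\]
Hence
\[
\big\|\sup_NA_Nf\big\|_p\ge\tfrac23\big(\sqrt d/5\big)^{1/p}\|f\|_p\ge\tfrac18d^{1/(2p)}\|f\|_p.
\]
Since $\sup_N|A_Nf|\le|f|+V^r(A_Nf)$, the order in \eqref{eq:var} is optimal as well.

Next let $X=\R/2\pi\Z$, let every $T_i$ be induced by the rotation through $d^{-3/2}$, and let $f(x)=e^{ix}$. From $\cos u\ge1-u^2/2$ we get, for $N\le d$,
\[
A_Nf=a_Ne^{i(N-1)/(2\sqrt d)}f,\qquad 1\ge a_N\ge\Big(1-\frac1{24d}\Big)^d\ge\frac{23}{24}.
\]
The phase crosses an interval of length about $\sqrt d/2$ in steps of size $1/(2\sqrt d)$. So for large $d$ we have $V^r(A_Nf)\gtrsim d^{1/(2r)}$ everywhere. This contradicts \eqref{eq:var} when $r<p$.
\end{proof}

\section{The role of commutativity}
\begin{proof}[Proof of Theorem~\ref{thm:nc}]
Let $0<\varepsilon<1$. Give $\Omega=\{0,\dots,m\}$ the uniform measure. Let $F_j$ be the conditional expectation which averages over $\{0,\dots,j\}$ and leaves the other values unchanged. Since $p'$ is the best constant in Hardy's inequality for sequences, we can choose $m$ and $h\ge0$ so that $\tilde h(j):=F_jh(j)$ satisfies $\|\tilde h\|_p>(p'-\varepsilon)\|h\|_p$.

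Order $X=\Omega^d$ lexicographically. For $k\in X$ let $E^i_k$ act in the variable $x_i$ as $F_0$, $F_{k_i}$ or $F_m$, according as $(k_1,\dots,k_{i-1})$ precedes, equals or follows $(x_1,\dots,x_{i-1})$. For each $i$ these are conditional expectations onto $\sigma$-algebras which decrease with $k$. Let $f(x)=\prod_jh(x_j)$. By induction on $i$,
\[
E^i_k\cdots E^1_kf(x)=\prod_{j\le i}F_{k_j}h(x_j)\prod_{j>i}h(x_j)\quad\text{whenever $x_j=k_j$ for all $j<i$}.
\]
Taking $i=d$ and $k=x$ gives $\prod_j\tilde h(x_j)$. Therefore
\begin{equation}\label{eq:nc}
\big\|\max_kE^d_k\cdots E^1_kf\big\|_p>(p'-\varepsilon)^d\|f\|_p.
\end{equation}

Label the elements of $X$ in increasing order by $0,\dots,K$. For $n\ge2$ put $\lambda_k=1-n^{-2k-1}$ for $0\le k<K$, and let $\lambda_{-1}=0$, $\lambda_K=1$ and $E^i_{K+1}=0$. The operator
\[
T_{d+1-i}:=\sum_{k=0}^K(\lambda_k-\lambda_{k-1})E^i_k=\sum_{k=0}^K\lambda_k(E^i_k-E^i_{k+1})
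\]
is a convex combination of conditional expectations, hence a self-adjoint Markov operator. The second sum is its spectral decomposition. As $n\to\infty$, the number $M_{n^{2k}}(\lambda_j)$ tends to $1$ if $j\ge k$ and to $0$ if $j<k$. Hence $A_{n^{2k}}\to E^d_k\cdots E^1_k$ for every $k$. For large $n$, inequality \eqref{eq:nc} shows that the constant in \eqref{eq:iter} must exceed $(p'-\varepsilon)^d$.
\end{proof}

\end{document}
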